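\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\title[Deformations in the large]{Deformations in the Large of Canonically Polarized Manifolds}
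\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the connected components of the Teichm\"uller and Riemann moduli stacks that contain a manifold with ample canonical bundle. We show, in every dimension, that all complex structures of such a component are Moishezon of general type and have the same plurigenera and Hodge numbers. The component is a Deligne--Mumford stack of finite dimension, and it maps with discrete fibers to an algebraic stack of finite type. No K\"ahler assumption is made on the deformations. This matters: in each dimension at least five, we construct such a component in which the K\"ahler structures are not dense.
\end{abstract}

\maketitle

\section{Introduction.}

Let $X$ be a compact complex surface with ample canonical bundle. However far its complex structure is deformed, it remains a minimal surface of general type, by the work of Kodaira and Iitaka \cite{Ii}. The canonical models of these surfaces form a quasi-projective moduli space \cite{Gi}. The whole deformation class of $X$, which is an analytic object, is therefore governed by algebraic geometry.

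In higher dimension both sides of this picture still exist. Viehweg \cite{Vi} constructed quasi-projective moduli spaces of \emph{canonically polarized} manifolds, that is, of manifolds with ample canonical bundle. Meersseman \cite{Me} organized all complex structures on a compact smooth manifold into the Teichm\"uller and Riemann moduli stacks, and proved that they are analytic wherever the dimension of the automorphism group is bounded. The canonically polarized structures form an open part of these stacks. What else lies in the connected components that meet this part?

The difficulty is that none of the usual algebraicity conditions is both open and closed. A limit of projective manifolds may be Moishezon without being K\"ahler \cite{Hi}. A small deformation of a Moishezon manifold may fail to be bimeromorphic to any K\"ahler manifold \cite{Cam,LP}. Moreover, deformation spaces can have arbitrarily many branches \cite{Va}. So a path could reach a non-projective limit along one branch and leave algebraic geometry along another.

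The known results control one step of such a path. Koll\'ar \cite{Ko1} proved that small deformations of a \emph{projective} variety of general type with canonical singularities are projective, with the same plurigenera. He conjectures that general type is an open condition without projectivity \cite{Ko2}. Rao and Tsai \cite{RT} extended Siu's invariance of plurigenera \cite{Siu} to smooth families whose fibers are \emph{all} Moishezon. Li, Liu and Rao \cite{LLR} proved that nefness of the canonical bundle is constant in smooth \emph{K\"ahler} families. Closest to this paper, Li \cite{Li1} studies smooth limits of canonically polarized manifolds over a disc. He shows that they need not be K\"ahler, and he uses the constancy of the second Betti number to exclude fixed divisors from the pluricanonical systems of a limit. Entire connected components have been described for other classes, such as tori \cite{Cat} and hyperk\"ahler manifolds \cite{LS}.

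Our main result is that \emph{every compact complex manifold deformation equivalent to a canonically polarized manifold is Moishezon of general type, with the same plurigenera}. We obtain it by exhibiting a property, a little weaker than ampleness of the canonical bundle, that is both open and closed among all compact complex manifolds. It follows that the corresponding components of the two stacks are finite-dimensional and map with discrete fibers to an algebraic stack of finite type.

We also show that the question cannot be reduced to the study of limits. From dimension five on, such a component may contain a whole open set of non-K\"ahler structures. This contrasts with a theorem of Liu and Shen \cite[Theorem 2]{LS}: in a family of manifolds of Fujiki's class $\mathcal C$ over a connected \emph{smooth} base, the K\"ahler locus is empty or dense.

We do not settle Koll\'ar's conjecture for arbitrary manifolds of general type; see Problem \ref{pb2}. The precise statements, Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}, are given in the next section.

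\section{Definitions and statements of the main results}

\subsection{Deformations in the large.}
Throughout, $X$ is a compact connected complex manifold of dimension $n\geq 3$. A \emph{family} is a smooth proper morphism $\pi:\X\to S$ of complex spaces with connected fibers. We write $X_s$ for its fibers, $\omega$ for its relative canonical bundle, and $\Delta$ for a disc. Two manifolds are \emph{deformation equivalent} if they are joined by a finite chain of families over connected bases. We set $P_m(X)=h^0(X,mK_X)$.

As in \cite{Me}, $\I$ is the space of integrable complex operators on the oriented smooth manifold underlying $X$, and $X_J$ is the complex manifold defined by $J\in\I$. For a connected component $\I_0$ of $\I$, we denote by $\mathcal T(X,\I_0)$ and $\mathcal M(X,\I_0)$ the corresponding Teichm\"uller and Riemann moduli stacks. By Kuranishi's theorem, every structure near $J$ is isomorphic to a nearby fiber of the Kuranishi family of $X_J$. We denote the base of this family by $\mathrm{Kur}(X_J)$.

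\subsection{Canonical models.}\label{canonical}
Assume that $X$ is of \emph{general type}, that is, $K_X$ is big. Then $X$ is Moishezon, and its canonical ring is finitely generated \cite{BCHM}. The canonical model
\[
N=\operatorname{Proj}\bigoplus_{m\geq 0}H^0(X,mK_X)
\]
is a normal projective variety with canonical singularities and ample canonical class. Its singularities are rational, hence Cohen--Macaulay \cite[5.10, 5.22]{KM}. There is a projective birational morphism $g:N'\to N$ with $N'$ terminal and $K_{N'}=g^*K_N$ \cite[Corollary 1.4.3]{BCHM}. The singular locus of $N'$ has codimension at least three \cite[5.18]{KM}.

An integer $m\geq 2$ is \emph{suitable} for $X$ if $\bigoplus_jH^0(X,jmK_X)$ is generated in degree one. Then $mK_N$ is Cartier and embeds $N$ into some $\PP^r$. Multiples of a suitable integer are suitable. Let $B\subset X$ be the common zero set of all pluricanonical forms. We put $U=X\setminus B$ and let $f:U\to N$ be the natural morphism.

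Choose a projective manifold $W$ with birational morphisms $p:W\to X$ and $q':W\to N'$, compatible with $f$, and set $q=g\circ q'$. Then
\begin{equation}\label{zariski}
p^*K_X=q^*K_N+F,\qquad F\geq0,\qquad \Supp F=p^{-1}(B).
\end{equation}
For a prime divisor $G$ of $W$, the discrepancies satisfy
\begin{equation}\label{discrep}
a(G,N)=a(G,N')=a(G,X)+\operatorname{mult}_GF .
\end{equation}
As $X$ is smooth, $a(G,X)\geq1$ if $G$ is $p$-exceptional, and the exceptional locus of $p$ is a divisor. So this locus and $\Supp F$ both lie in the exceptional locus of $q$. Let $\Sigma\subset N$ be the image of the latter. It has codimension at least two, and $f$ identifies a Zariski open subset $X^*$ of $U$ with the smooth variety $N^*=N\setminus\Sigma$.

A prime divisor of $X$ is \emph{exceptional} if it lies in $X\setminus X^*$. Its \emph{center} is the image of its strict transform under $q$. It is of \emph{Du Val type} if its center has codimension two and its discrepancy over $N$ is zero. We write $e(X)$ for the number of exceptional prime divisors, and $d(X)\leq e(X)$ for the number of those of Du Val type. By \eqref{discrep}, a divisor of discrepancy zero is exceptional neither over $X$ nor over $N'$. Hence $d(X)$ is also the number of $g$-exceptional prime divisors whose image has codimension two.

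\begin{definition}\label{acp}
The manifold $X$ is \emph{almost canonically polarized} if it is of general type and $e(X)=d(X)$. Equivalently, it is of general type and every prime divisor $D$ of $X$ satisfies:
\begin{enumerate}
\item[(a)] $D$ is not contained in $B$;
\item[(b)] $f(D\cap U)$ has dimension at least $n-2$.
\end{enumerate}
\end{definition}

A canonically polarized manifold is almost canonically polarized. The definition requires neither that $X$ be K\"ahler nor that $K_X$ be nef.

\subsection{Statement of the main results}

\begin{theorem}\label{thmA}
Let $X$ be canonically polarized, or only almost canonically polarized. Let $X'$ be a compact complex manifold deformation equivalent to $X$. Then $X'$ is almost canonically polarized. In particular, it is Moishezon of general type. It has the same plurigenera and the same Hodge numbers as $X$.
\end{theorem}

\begin{theorem}\label{thmB}
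Let $\I_0$ be a connected component of $\I$ that contains an almost canonically polarized structure.
\begin{enumerate}
\item[(i)] All structures of $\I_0$ are of general type, and $\mathcal T(X,\I_0)$ and $\mathcal M(X,\I_0)$ are Deligne--Mumford analytic stacks.
\item[(ii)] The formation of canonical models defines a morphism from $\mathcal M(X,\I_0)$ to the analytification of an algebraic Deligne--Mumford stack of finite type.
\item[(iii)] This morphism has discrete fibers: each $J\in\I_0$ is isolated among the points of $\mathrm{Kur}(X_J)$ with the same canonical model. The dimension of $\mathrm{Kur}(X_J)$ is bounded on $\I_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmC}
For every $n\geq5$, there is a canonically polarized $n$-fold which is deformation equivalent to a manifold having no K\"ahler small deformation. Thus the K\"ahler structures are not dense in its component $\I_0$.
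\end{theorem}

\subsection{Strategy of proof and organization of the paper.}
In Section \ref{open} we prove that the condition of Definition \ref{acp} is open. The point is that the base locus $B$ only affects the canonical model in codimension three, which is enough for $H^1(X,mK_X)$ to vanish.

Closedness is the inequality $e(X_0)\leq d(X_0)$ for a limit $X_0$. To prove it we cut the canonical models down to surfaces with Du Val singularities. The exceptional divisors of $X_0$ then give independent vectors in a root lattice, which are invariant under a monodromy group. This monodromy is only known up to the Weyl group, but that suffices to count its invariants. The tools are collected in Section \ref{sections} and the count is made in Section \ref{limits}.

Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{main}, and Theorem \ref{thmC} in Section \ref{examples}.

\section{A vanishing theorem and small deformations.}\label{open}

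We keep the notation of Section \ref{canonical} and set
\[
Z=q(\Supp F),\qquad V=f^{-1}(N\setminus Z)\subset U .
\]
A familiar discrepancy computation shows that a flip of a smooth projective variety has its flipped locus in codimension at least three. The next lemma reaches a similar conclusion on a manifold that may have no extremal contraction.

\begin{lemma}\label{codim3}
Let $X$ be almost canonically polarized. Then $Z$ has codimension at least three, $f:V\to N\setminus Z$ is proper and crepant, and $X\setminus V$ is an analytic set of codimension at least two.
\end{lemma}

\begin{proof}
By (a), every component $G$ of $F$ is $p$-exceptional. So \eqref{discrep} gives
\begin{equation}\label{big}
a(G,N)>1\quad\text{for every component $G$ of $F$.}
\end{equation}

Let $h:X\dashrightarrow N'$ be the natural map. We first claim that $f$ sends the indeterminacy locus of $h|_U$ into a subvariety of codimension at least three. Let $\Gamma$ be the normalized graph of $h$. Since $X$ is smooth, the exceptional locus of $\Gamma\to X$ is a divisor. Let $D$ be one of its components whose image meets $U$. Then $a(D,N')\geq1$, so the images of $D$ in $X$ and in $N'$ both have dimension at most $n-2$. If the image of $D$ in $N$ had dimension $n-2$, both would be generically finite over it. As $\Gamma\to X\times N'$ is finite, this would give $\dim D=n-2$, which is absurd. The claim follows.

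Suppose now that a component $G$ of $F$ has $\dim q(G)=n-2$. By \eqref{big}, $T=q'(G)$ is not a divisor. So $T$ has codimension two, and $N'$ is smooth at its general point. Blowing up $T$ produces a divisor $E$ over $T$ with $a(E,N)=1$. We may assume that $E$ lies on $W$, since further blow-ups do not change $Z$. By \eqref{big}, $E$ is not a component of $F$.

Take a general point $w$ of $E$, and put $x=p(w)$ and $y=q'(w)$. Then $x\in U$, the point $y$ is general in $T$, and $f(x)$ is general in $q(G)$. By the claim, $h$ is holomorphic at $x$. Near $x$ we have $K_X=h^*K_{N'}$ by \eqref{zariski}, so the Jacobian of $h$ does not vanish at $x$. Hence $h^{-1}$ is holomorphic at $y$, and $p$ maps the whole fiber $q'^{-1}(y)$ to $x$. But this fiber meets $G\subset p^{-1}(B)$. This contradiction proves the first assertion.

By \eqref{zariski} we have $X\setminus V=p(q^{-1}(Z))$ and $p^{-1}(V)=q^{-1}(N\setminus Z)$. So $X\setminus V$ is analytic, and $f|_V$ is proper and crepant. By (a) and (b), $X\setminus V$ contains no divisor.
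\end{proof}

\begin{proposition}\label{vanishing}
If $X$ is almost canonically polarized and $m$ is suitable, then $H^1(X,mK_X)=0$.
\end{proposition}

\begin{proof}
We use Scheja's extension theorem \cite[Chapter II, \S3]{BS}. For a locally free sheaf on a Cohen--Macaulay complex space, restriction to the complement of an analytic set of codimension at least $c$ is bijective on $H^i$ for $i\leq c-2$ and injective for $i=c-1$. The singularities of $N$ are rational and $\OO_V(mK_X)=f^*\OO_N(mK_N)$. So Lemma \ref{codim3} gives
\[
H^1(X,mK_X)\hookrightarrow H^1(V,mK_X)\simeq H^1(N\setminus Z,mK_N)\simeq H^1(N,mK_N).
\]
The last group is zero by Kawamata--Viehweg vanishing, as $(m-1)K_N$ is ample.
\end{proof}

\begin{corollary}\label{openness}
Let $\pi:\X\to\Delta$ be a family. The set of $t$ such that $X_t$ is almost canonically polarized is open. If it is not empty, all fibers are of general type.
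\end{corollary}

\begin{proof}
Assume that $X_0$ is almost canonically polarized and let $m$ be suitable for it. By Proposition \ref{vanishing} and cohomology and base change, each $\pi_*\omega^{jm}$ is locally free near $0$, with fibers $H^0(X_t,jmK_{X_t})$. So $P_{jm}(X_0)$ is the generic value of $P_{jm}(X_t)$ on $\Delta$, which is its minimum. Hence all fibers are of general type.

After shrinking $\Delta$, extend a basis of $H^0(X_0,mK_{X_0})$ to $\X$. This gives a meromorphic map $\Phi:\X\dashrightarrow\PP^r\times\Delta$ with base locus $\mathcal B$. Let $\mathcal B'$ be the union of $\mathcal B$ and of the set of points outside $\mathcal B$ at which the fiber of $\Phi$ has dimension at least two. It is analytic, as one sees on the graph of $\Phi$. By (a) and (b), $\mathcal B'\cap X_0$ has dimension at most $n-2$. By semicontinuity, so does $\mathcal B'\cap X_t$ for small $t$.

For such $t$, a prime divisor $D$ of $X_t$ is not contained in $\mathcal B$, and its image under $\Phi$ has dimension at least $n-2$. On $X_t\setminus\mathcal B$ the map $\Phi$ factors through the canonical model. So $D$ satisfies (a) and (b).
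\end{proof}

\section{Surface sections and their monodromy.}\label{sections}

Let $X$ be of general type, with $N\subset\PP^r$ embedded by a suitable integer. We consider proper crepant resolutions
\[
\nu:\widetilde N\longrightarrow N\setminus Z',\qquad \operatorname{codim}Z'\geq3,
\]
of the following two kinds. The first is the restriction of $g$, where $Z'$ is the image of the singular locus of $N'$. The second is $f:V\to N\setminus Z$, when $X$ is almost canonically polarized. In both cases $\nu$ has $d(X)$ exceptional prime divisors with image of codimension two. All these spaces are algebraic spaces, so Bertini's theorem and generic local triviality apply to them.

Let $\GG$ be the Grassmannian of linear subspaces $\ell\subset\PP^r$ of codimension $n-2$. Put $S_\ell=N\cap\ell$ and $\widetilde S_\ell=\nu^{-1}(S_\ell)$.

\begin{lemma}\label{slices}
There is a dense Zariski open set $\GG^\circ\subset\GG$ over which the following holds.
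\begin{enumerate}
\item[(i)] The space $\ell$ misses $Z'$, and $S_\ell$ is a surface with Du Val singularities, smooth outside the finite set $\Sigma\cap\ell$. These finite sets form an unramified covering of $\GG^\circ$, along which the family $(S_\ell)$ is Whitney equisingular.
\item[(ii)] The surfaces $\widetilde S_\ell$ are the minimal resolutions of the $S_\ell$ and form a smooth proper family. The monodromy permutes their exceptional curves, with $d(X)$ orbits.
\item[(iii)] If $X$ is almost canonically polarized and $\widetilde N=V$, the restriction map $H^2(X,\R)\to H^2(\widetilde S_\ell,\R)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
A general surface section of a variety with canonical singularities has Du Val singularities \cite[4.20, 5.17]{KM}. The rest of (i) is generic transversality and generic equisingularity. By Bertini's theorem and adjunction, $\widetilde S_\ell\to S_\ell$ is a crepant resolution, hence the minimal one.

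Among the components of the exceptional locus of $\nu$, a general $\widetilde S_\ell$ meets only those with image of codimension two. These are the $d(X)$ divisors mentioned above. Each of them cuts a non-empty curve on $\widetilde S_\ell$, and two such curves have no common component. For each such divisor $D$, the space $\{(y,\ell): y\in D,\ \nu(y)\in\ell\}$ is a Grassmann bundle over $D$, so it is irreducible. The monodromy is therefore transitive on the components of $D\cap\widetilde S_\ell$. This proves (ii).

For (iii), we use the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}: such a variety and a general linear section of dimension $k$ form a $k$-connected pair. So a class $x\in H^2(X,\R)$ that vanishes on $\widetilde S_\ell$ vanishes on $X^*\simeq N^*$. It is then a linear combination of exceptional divisors, all of which are of Du Val type. Their restrictions to $\widetilde S_\ell$ are linearly independent, because the intersection form on exceptional curves is negative definite. Hence $x=0$.
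\end{proof}

Let $L$ be an orthogonal sum of negative definite root lattices of types $A$, $D$, $E$, with a chosen basis of simple roots. Let $\mathsf W$ be its Weyl group and $L^*$ its dual lattice.

\begin{lemma}\label{weyl}
Let $\rho_0$ and $\rho$ be two actions of a group on $L$ by isometries. Assume that $\rho_0$ permutes the simple roots. Assume also that the two actions induce the same permutations of the irreducible summands and the same action on $L^*/L$. Then
\[
\dim (L\otimes\R)^{\rho}\leq\dim (L\otimes\R)^{\rho_0}.
\]
\end{lemma}

\begin{proof}
The isometry group of an irreducible root lattice is the semidirect product of its Weyl group and of the group of symmetries of its Dynkin diagram. The first acts trivially on the discriminant group. The second acts faithfully on it, as one reads off the tables in \cite{Bo}. So $\rho(\gamma)\in\mathsf W\rho_0(\gamma)$ for every $\gamma$.

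The closed fundamental chamber meets each $\mathsf W$-orbit exactly once and is stable under $\rho_0$. Let $x$ be fixed by $\rho$, and let $x^+$ be the point of $\mathsf Wx$ in this chamber. As $\mathsf W$ is normal in the isometry group,
\[
\rho_0(\gamma)x^+\in\mathsf W\rho_0(\gamma)x=\mathsf W\rho(\gamma)x=\mathsf Wx .
\]
Hence $\rho_0(\gamma)x^+=x^+$. So the vector space $(L\otimes\R)^\rho$ is contained in the union of the finitely many $\mathsf W$-translates of $(L\otimes\R)^{\rho_0}$.
\end{proof}

\section{Limits of almost canonically polarized manifolds.}\label{limits}

We need two known results.

\begin{theorem}[Rao--Tsai {\cite[Theorem 1.2]{RT}}]\label{raotsai}
In a family over a disc whose fibers are all Moishezon manifolds, every plurigenus is constant.
\end{theorem}

\begin{theorem}[Brieskorn, Tyurina; see {\cite[4.28]{KM}}]\label{brieskorn}
After shrinking the base and making a finite base change, a flat deformation of a Du Val singularity has a simultaneous resolution which is the minimal resolution on every fiber.
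\end{theorem}

As in \cite{Li1}, the following proposition draws on the constancy of $H^2$. Here the nearby fibers may themselves be non-projective, with base points and singular canonical models. This is what allows the statement to be iterated.

\begin{proposition}\label{closedness}
Let $\pi:\X\to\Delta$ be a family. The set $\Delta'$ of those $t$ for which $X_t$ is almost canonically polarized is closed.
\end{proposition}

\begin{proof}
Assume that $0$ is in the closure of $\Delta'$. By Corollary \ref{openness}, $\Delta'$ is open and all fibers are of general type. We must show that $e(X_0)\leq d(X_0)$. Objects attached to $X_t$ carry the index $t$.

\medskip
\emph{Step 1. The family of canonical models.}
Let $m$ be suitable for $X_0$. By Theorem \ref{raotsai} and Grauert's theorem, $\pi_*\omega^{jm}$ is a vector bundle with fibers $H^0(X_t,jmK_{X_t})$. The maps
\begin{equation}\label{sym}
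\operatorname{Sym}^j\pi_*\omega^m\longrightarrow\pi_*\omega^{jm}
\end{equation}
are onto at $0$. So they are all onto outside a countable set $\Lambda$ which does not contain $0$.

A frame of $\pi_*\omega^m$ defines a meromorphic map $\Phi:\X\dashrightarrow\PP^r\times\Delta$. Its image $\N$ is reduced and irreducible, hence flat over $\Delta$. For $t\notin\Lambda$, the fiber $\N_t$ is the canonical model $N_t$, as a complex space. Indeed $\N_t$ contains $N_t$, and the kernels of \eqref{sym} consist of equations of $\N$ which restrict at $t$ to all the equations of $N_t$.

By flatness, $\N$ is smooth over $\Delta$ along $N_0^*$. The map $\Phi$ is a local biholomorphism onto $\N$ at the points of $X_0^*$, and it is injective on $X_0^*$. So it has a holomorphic inverse $\Psi$ on a neighborhood in $\N$ of any given compact subset of $N_0^*$.

\medskip
\emph{Step 2. Cutting the surface sections in two.}
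Apply Lemma \ref{slices} to $X_0$ and to the resolution of the first kind. We obtain an open set $\GG^\circ_0$ and surfaces $\widetilde S_{\ell,0}$. Choose a connected, relatively compact open set $\Omega\subset\GG_0^\circ$ such that $\pi_1(\Omega)\to\pi_1(\GG_0^\circ)$ is onto. Put $S_{\ell,t}=\N_t\cap\ell$. Since $N_0$ is Cohen--Macaulay, $t\mapsto S_{\ell,t}$ is a flat deformation of $S_{\ell,0}$ for $\ell\in\Omega$.

Let $\mathbb B_\ell\subset\PP^r$ be the union of the closed balls of radius $\varepsilon$ centered at the points of $\Sigma_0\cap\ell$. By Whitney equisingularity we can fix $\varepsilon$ so that, for all $\ell\in\overline\Omega$, these are disjoint Milnor balls for $S_{\ell,0}$. Let $O_{\ell,t}$ be the part of $S_{\ell,t}$ outside the interior of $\mathbb B_\ell$. The union of the $O_{\ell,0}$, $\ell\in\overline\Omega$, is a compact subset of $N_0^*$. So, after shrinking $\Delta$, the $O_{\ell,t}$ lie in the domain of $\Psi$ and form a differentiable bundle of compact manifolds with boundary over $\Omega\times\Delta$.

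As $\Delta'$ is open, there is a sequence $t_k\to0$ in $\Delta'\setminus\Lambda$. Apply Lemma \ref{slices} to each $X_{t_k}$, now with the resolution of the second kind. By Baire's theorem there is a point $\ell_0\in\Omega$ which lies in all the sets $\GG^\circ_{t_k}$. Fix $t=t_k$ so small that Theorem \ref{brieskorn} applies to all singularities of $S_{\ell_0,0}$ on a disc containing $t$. Put $\Omega'=\Omega\cap\GG_t^\circ$. It is the complement of a proper analytic subset of $\Omega$, so $\pi_1(\Omega')\to\pi_1(\GG_0^\circ)$ is still onto.

For $s\in\{0,t\}$ and $\ell\in\Omega'$, let $M_{\ell,s}$ be the part of $\widetilde S_{\ell,s}$ lying over $\mathbb B_\ell$. For each $s$ these form a bundle of compact manifolds with boundary over $\Omega'$. Inside $X_t$ we have
\begin{equation}\label{cut}
\widetilde S_{\ell,t}=M_{\ell,t}\cup\Psi(O_{\ell,t}).
\end{equation}
The boundary bundles $(\partial M_{\ell,0})$ and $(\partial M_{\ell,t})$ over $\Omega'$ are identified by transport along the segment $[0,t]$.

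\medskip
\emph{Step 3. Comparing the two monodromies.}
The manifold $M_{\ell_0,0}$ is a disjoint union of balls and of regular neighborhoods of $A$, $D$, $E$ configurations of curves. So $L=H_2(M_{\ell_0,0},\Z)$ is a sum of root lattices, and the exceptional curves are simple roots. Theorem \ref{brieskorn} gives an orientation preserving diffeomorphism $M_{\ell_0,0}\to M_{\ell_0,t}$ which extends, up to isotopy, the identification of the boundaries. The two bundles of Step 2 thus define two isometric actions $\rho_0$ and $\rho_t$ of $\pi_1(\Omega',\ell_0)$ on $L$.

By Lemma \ref{slices}(ii), $\rho_0$ permutes the simple roots with $d(X_0)$ orbits. Each connected component of $M=M_{\ell_0,0}$ is simply connected and has connected boundary. Hence the permutation of the summands of $L$ can be read on $\partial M$. So can the action on $L^*/L$, by the exact sequence
\[
0\to H_2(M,\Z)=L\to H_2(M,\partial M,\Z)=L^*\to H_1(\partial M,\Z)\to0 .
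\]
The boundary bundles being isomorphic, Lemma \ref{weyl} applies and gives
\begin{equation}\label{count}
\dim(L\otimes\R)^{\rho_t}\leq d(X_0).
\end{equation}

\medskip
\emph{Step 4. The exceptional divisors of the limit.}
Let $\mathcal E$ be the subspace of
\[
H^2(X_0,\R)=H^2(\X,\R)=H^2(X_t,\R)
\]
spanned by the exceptional prime divisors of $X_0$. The pull-back to $W_0$ of a combination of these divisors is exceptional over $N_0$. By the negativity lemma \cite[3.39]{KM}, it is numerically trivial only if it is zero. So $\dim\mathcal E=e(X_0)$.

Restrict $x\in\mathcal E$ to $M_{\ell_0,t}\subset X_t$. This gives an element of $H^2(M_{\ell_0,t},\R)\simeq L\otimes\R$. It is fixed by $\rho_t$, since it comes from a class on $X_t$. We claim that the resulting map
\[
\mathcal E\longrightarrow(L\otimes\R)^{\rho_t}
\]
is injective.

A class $x\in\mathcal E$ vanishes on $X_0^*$, hence on $\Psi(O_{\ell_0,0})$. By homotopy in $\X$, it vanishes on $\Psi(O_{\ell_0,t})$. The two pieces of \eqref{cut} meet along a union of rational homology spheres. So, if $x$ also vanishes on $M_{\ell_0,t}$, it vanishes on $\widetilde S_{\ell_0,t}$ by the Mayer--Vietoris sequence. Then $x=0$ by Lemma \ref{slices}(iii).

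With \eqref{count}, we obtain $e(X_0)\leq d(X_0)$.
\end{proof}

\section{The components of the Teichm\"uller and Riemann moduli stacks.}\label{main}

\begin{proof}[Proof of Theorem \ref{thmA}]
Two points of a connected complex space are joined by a finite chain of holomorphic discs, as one sees by resolving its irreducible components. So it is enough to treat a family over a disc with one almost canonically polarized fiber. By Corollary \ref{openness} and Proposition \ref{closedness}, all its fibers are almost canonically polarized. The plurigenera are constant by Theorem \ref{raotsai}. A Moishezon manifold satisfies $\sum_{i+j=k}h^{i,j}=b_k$, and the Hodge numbers are upper semicontinuous. So they are constant too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(i) Apply Theorem \ref{thmA} to Kuranishi families. It shows that the almost canonically polarized structures form an open and closed subset of $\I$, on which the plurigenera are locally constant. So this subset contains $\I_0$. For $J\in\I_0$, the group $\operatorname{Aut}(X_J)$ embeds into the automorphism group of the canonical model, which is finite. By \cite{Me}, the two stacks have \'etale analytic atlases when there are no holomorphic vector fields. Their stabilizers are finite, so they are Deligne--Mumford.

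(ii) The canonical models of the $X_J$, $J\in\I_0$, all have the same dimension and volume. Hence they form a bounded family \cite{HMX}. So there is an integer $m$ which is suitable for all of them, and such that the ideals of their $m$-canonical images in $\PP^r$ are generated in bounded degree. These images have the same Hilbert polynomial. Let $\mathsf H$ be the open subscheme of the corresponding Hilbert scheme on which $\mathrm{PGL}_{r+1}$ has finite stabilizers. Then $[\mathsf H/\mathrm{PGL}_{r+1}]$ is a Deligne--Mumford stack of finite type.

Let $\pi:\X\to S$ be an object of $\mathcal M(X,\I_0)$, where $S$ may be non-reduced. By Proposition \ref{vanishing}, the sheaves $\pi_*\omega^{jm}$ are locally free and commute with every base change. By Nakayama's lemma, their sum is an algebra generated in degree one, with relations in bounded degree. Its Proj is a flat family of subspaces of $\PP(\pi_*\omega^m)$, whose fibers are the canonical models. This defines a morphism from $S$ to the analytification of $[\mathsf H/\mathrm{PGL}_{r+1}]$, compatibly with base change.

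(iii) Let $N$ be the canonical model of $X_J$. A frame of $\pi_*\omega^m$ gives a holomorphic map of germs $\mathrm{Kur}(X_J)\to\mathsf H$. Suppose that $J$ is not isolated in the preimage of the orbit of $[N]$. Then there is a non-constant arc $\Delta\to\mathrm{Kur}(X_J)$ centered at $J$ over which the family of canonical models is $N\times\Delta$. Let $\X\to\Delta$ be the induced family, and consider the bimeromorphic map $\chi:\X\dashrightarrow N'\times\Delta$.

The exceptional divisors of each $X_t$ have discrepancy zero, so $X_t\dashrightarrow N'$ contracts no divisor. Therefore $\chi$ contracts no divisor dominating $\Delta$. It contracts no fiber either, being a local biholomorphism along each $X_t^*$. So $\chi$ is a local biholomorphism outside a set of codimension at least two. We conclude as in \cite[\S3]{Li2}. The vector field $\partial/\partial t$ pulls back by $\chi$ and extends to $\X$ by Hartogs' theorem. Its flow trivializes the family near $0$.

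But the Kuranishi family of $X_J$ is universal, since $X_J$ has no non-zero holomorphic vector field. So the arc is constant, a contradiction. In particular the germ $\mathrm{Kur}(X_J)\to\mathsf H$ is finite, and $\dim\mathrm{Kur}(X_J)\leq\dim\mathsf H$.
\end{proof}

\begin{corollary}\label{three}
A threefold deformation equivalent to a canonically polarized threefold is a crepant resolution of its canonical model.
\end{corollary}

\begin{proof}
By Theorem \ref{thmA} and Lemma \ref{codim3}, $Z$ is finite. So $q$ is constant on the fibers of $p$, and $f$ extends holomorphically to $X$. The base locus $B$ is then a divisor, hence is empty by (a).
\end{proof}

Two questions remain open.

\begin{problem}\label{pb1}
Does Corollary \ref{three} hold in every dimension? Is the stack $\mathcal M(X,\I_0)$ of Theorem \ref{thmB} itself algebraic of finite type?
\end{problem}

\begin{problem}\label{pb2}
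Is general type invariant under all deformations of compact complex manifolds? This contains the smooth case of Koll\'ar's conjecture \cite{Ko2}. If $B$ contains a divisor, then $Z$ may have codimension two and the proof of Proposition \ref{vanishing} breaks down.
\end{problem}

\section{Examples.}\label{examples}

\begin{example}{\bf Classical families.}
Theorems \ref{thmA} and \ref{thmB} apply to smooth complete intersections of general type and to compact quotients of bounded domains. They also apply to every crepant resolution of a canonical model that contracts no divisor to a subvariety of codimension three or more. Products of minimal surfaces of general type are of this kind, and so are their Hilbert schemes of points.

The sign of the canonical bundle is essential. There are Moishezon twistor spaces with big anticanonical bundle which have small deformations outside Fujiki's class $\mathcal C$ \cite{Cam,LP}.
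\end{example}

\begin{example}{\bf An open set of non-K\"ahler structures.}
We now prove Theorem \ref{thmC}. Making opposite local choices in a resolution, so as to create an effective curve homologous to zero, is Hironaka's idea \cite{Hi}. Our local model is Mukai's elementary transformation \cite{Mu}; compare the non-K\"ahler limits of \cite{Li1}. We add a twist by a flat line bundle, which makes the null-homologous curve survive in every small deformation.

\medskip
\emph{Step 1. The local model.}
The cone of $3\times3$ matrices $A$ of rank at most one is Gorenstein and has two small resolutions. The first remembers a line containing $\im A$, and the second a plane contained in $\ker A$. On each of them the function $u=\tr A$ is a submersion. Its zero fiber is $T^*\PP^2$, and the exceptional set is the zero section. Consider the projective family over the $u$-line
\[
\mathcal F=\{([h:A],u)\in\PP(\C\oplus \mathrm M_3(\C))\times\C \ :\ \rk A\leq1,\ \tr A=uh\}.
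\]
It is smooth over $\C$ outside the point $o=([1:0],0)$. Its divisor $\{h=0\}$ is the product of $\C$ and of the flag threefold.

Let $\C^*$ act on the central fiber $F_0$ by fixing $h$ and by
\begin{equation}\label{action}
\lambda\cdot A=\lambda\, g_\lambda Ag_\lambda^{-1},\qquad g_\lambda=\operatorname{diag}(1,\lambda,\lambda^2).
\end{equation}
The linear form $\phi(A)=A_{12}+A_{23}$ is invariant.

\medskip
\emph{Step 2. Doubling the singular point.}
Apply functorial principalization \cite[Theorem 3.35]{Ko3} to the ideal $(h,\phi)$. This modifies $\mathcal F$ only over $\{h=0\}$. Along this divisor, $\mathcal F$ and the ideal are \'etale locally products with the $u$-line. So the resulting projective family $\mathcal F'$ is still smooth over $\C$ outside $o$, and the action lifts to $F'_0$. The function $\phi/h$ becomes a morphism $\mathcal F'\to\PP^1$, which is invariant on $F_0'$.

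Let $D\to\PP^1$ be a double cover branched at two points of $\C^*$ which are regular values for $F'_0\to\PP^1$. Put $\mathcal G=\mathcal F'\times_{\PP^1}D$, restricted to a small disc $\Delta$ in the $u$-line. This is a flat projective Gorenstein family. It is smooth over $\Delta$ outside the two preimages $o_1,o_2$ of $o$.

Take the first small resolution at $o_1$ and the second at $o_2$. We obtain a family $\mathcal R\to\Delta$ of smooth fourfolds, with $R_u=G_u$ for $u\neq0$. The group $\C^*$ acts on $G_0$ and on $R_0$. The latter contains two invariant planes $\Pi_1,\Pi_2$ with normal bundle $\Omega^1_{\PP^2}$. Thus
\begin{equation}\label{normal}
H^0(\Pi_i,N_{\Pi_i/R_0})=0,\qquad H^1(\Pi_i,N_{\Pi_i/R_0})\simeq\C .
\end{equation}
In \eqref{action}, conjugation acts trivially on $H^1(\PP^2,\Omega^1)$, while the factor $\lambda$ rescales the normal bundle. So $\C^*$ acts on the line \eqref{normal} with weight $\pm1$.

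\medskip
\emph{Step 3. A null-homologous curve.}
Let $l_i\subset\Pi_i$ be lines. We claim that
\begin{equation}\label{null}
[l_1]+[l_2]=0\quad\text{in } H_2(R_0,\Z).
\end{equation}
For $x\in\PP^2$, the form $\phi$ is non-zero on the plane of traceless matrices with image in $x$, unless $x=[0:0:1]$. So, on a line $l$ avoiding this point, there is a $C^\infty$ family of traceless matrices $\sigma(x)$ with image $x$ and $\phi(\sigma(x))=1$.

Let $D^\circ\subset D$ be the preimage of $\C^*$, which is connected. A point $z\in D^\circ$ over $c$ defines the sphere $x\mapsto(c\,\sigma(x),z)$ in $R_0$, and all these spheres are homotopic. Near $o_1$ the sphere has the class of $l_1$. Near $o_2$ it has the class $k[l_2]$, where $k$ is the degree on $l$ of the line bundle $\C^3/\ker\sigma(x)$. This bundle is isomorphic to $\im\sigma(x)=\OO_l(-1)$. So $k=-1$, which proves \eqref{null}.

\medskip
\emph{Step 4. Two families with a common fiber.}
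Let $\mathsf A$ be an abelian surface. Let $(\mathcal L_v)_{v\in\Delta}$ be a holomorphic family in $\operatorname{Pic}^0(\mathsf A)$, trivial only at $v=0$. Let $Y_v$ and $\overline Y_v$ be the bundles over $\mathsf A$ with fibers $R_0$ and $G_0$ associated with the principal $\C^*$-bundle of $\mathcal L_v$. Put also
\[
Y'_u=R_u\times\mathsf A,\qquad \overline Y{}'_u=G_u\times\mathsf A .
\]
Then $Y_0=Y_0'$ and $\overline Y_0=\overline Y{}'_0$.

Take a relatively ample line bundle on $\mathcal G$. After passing to a power, its restriction to the normal variety $G_0$ is $\C^*$-linearized. Together with an ample bundle on $\mathsf A$, it gives an ample bundle $\mathcal A$ on $\overline Y_0$ which extends to both families. Replacing $\mathcal A$ by a power, we may assume that it is very ample, that $H^1(\overline Y_0,\mathcal A)=0$, and that $K_{\overline Y_0}\otimes\mathcal A$ is ample.

Choose a general section of $\mathcal A$ and extend it to both families. Its pull-backs cut out smooth fivefolds $X_v\subset Y_v$ and $X'_u\subset Y'_u$ for small $u$ and $v$, with $X_0=X'_0$. By adjunction, $X'_u$ is canonically polarized for small $u\neq0$.

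The inclusion $X_0\subset Y_0$ induces an isomorphism on $H_2$. Indeed, removing the submanifolds lying over $o_1$ and $o_2$, which have complex codimension two, changes neither group. On their complements the Lefschetz theorem quoted in the proof of Lemma \ref{slices} applies.

\medskip
\emph{Step 5. Stability.}
The chosen section cuts a smooth ample curve $C_{i,v}$ on the copy of $\mathsf A$ defined by $o_i$ in $\overline Y_v$. Its preimage $Q_{i,v}\subset X_v$ is a $\PP^2$-bundle over $C_{i,v}$. By Step 4 and \eqref{null}, a line in a fiber of $Q_{1,v}$ and a line in a fiber of $Q_{2,v}$ have opposite homology classes in $X_v$.

The manifold $Q_{i,v}$ is the transverse intersection of $X_v$ with the $\Pi_i$-bundle in $Y_v$. By \eqref{normal}, the direct image of its normal bundle on $C_{i,v}$ is zero, and the first higher direct image is the restriction of $\mathcal L_v^{\pm1}$. Hence
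\[
H^1(Q_{i,v},N_{Q_{i,v}/X_v})\simeq H^0(C_{i,v},\mathcal L_v^{\pm1}).
\]
The map $H_1(C_{i,v},\Z)\to H_1(\mathsf A,\Z)$ is onto, so $\operatorname{Pic}^0(\mathsf A)$ injects into $\operatorname{Pic}^0(C_{i,v})$. The group above is therefore zero for $v\neq0$.

By Kodaira's stability theorem \cite{Kod}, a compact submanifold whose normal bundle has vanishing $H^1$ persists in every small deformation of the ambient manifold. (Over a singular base, apply it to a resolution of the base.) Fix a small $v\neq0$. We apply this theorem first to $Q_{i,v}\subset X_v$, and then to a line in a fiber of $Q_{i,v}$, whose normal bundle in $Q_{i,v}$ is $\OO(1)\oplus\OO$. So every small deformation of $X_v$ contains two rational curves whose sum is homologous to zero, and is not K\"ahler.

The manifold $X_v$ is deformation equivalent to $X'_u$ through $X_0$. This proves Theorem \ref{thmC} for $n=5$. For $n>5$, take the product with a canonically polarized manifold $T$ of dimension $n-5$. The submanifolds $Q_{i,v}\times T$ are again stable, by the K\"unneth formula, and the same argument applies. \qed
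\end{example}

\end{document}
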